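\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Logarithmic quantum limits on product manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary Riemannian product of real-analytic negatively curved surfaces, hyperbolic manifolds and flat tori, with no assumption on multiplicities. We determine the limits of $\lambda^{-1}\log|\phi_\lambda|$ in a complex neighborhood of the manifold, where $\phi_\lambda$ is any eigenfunction of frequency $\lambda$, or any sum of eigenfunctions in a window of width $o(\lambda)$. It follows that exponential localization never occurs: the mass on any set of positive measure is at least $e^{-o(\lambda)}$, and the vanishing order is $o(\lambda)$. All analytic data of the Schr\"odinger equation can then be controlled, in any time, from any such set.
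\end{abstract}

\section{Introduction and main results}
\subsection{Setting}
Let $M$ be a closed connected Riemannian manifold, with normalized volume $\vol$ and nonnegative Laplacian $\triangle$. A local \emph{quantum limit} (QL) is a weak limit, as $\lambda\to+\infty$, of measures $|\phi_\lambda|^2\vol$, where $\triangle\phi_\lambda=\lambda^2\phi_\lambda$ and $\|\phi_\lambda\|_{L^2}=1$. All local QLs have full support if and only if $\int_\omega|\phi_\lambda|^2$ is bounded below for every nonempty open set $\omega$. In general one only has
\begin{equation}\label{general}
\int_\omega|\phi_\lambda|^2\geq c\,e^{-C\lambda},
\end{equation}
and $\phi_\lambda$ may vanish at a point to an order comparable to $\lambda$ (see \cite{DF,JL}). On an analytic manifold, this exponential behavior is recorded by the limits of $\lambda^{-1}\log|\phi_\lambda|$ in a complex neighborhood of $M$. We call them \emph{logarithmic QLs}.

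Humbert, Privat and Tr\'elat \cite{HPT} proved that full support of QLs passes from two manifolds to their product under a minimal multiplicity assumption, namely that each eigenvalue of the product is a sum of eigenvalues of the factors in only one way. This assumption fails for every square $M_1\times M_1$. Without it, an eigenfunction may be a long sum of products with different pairs of frequencies, and these may cancel. The aim of this article is to show that no cancellation occurs at the exponential scale, for the following manifolds:
\begin{enumerate}[label=$\bf (P)$,leftmargin=1.2cm]
\item\label{P} $M=M_0\times M_1\times\dots\times M_N$ is a Riemannian product, where $M_0=\R^m/\Gamma_0$ is a flat torus, $m,N\geq0$, and each $M_\ell$, $\ell\geq1$, is closed, connected, and either a real-analytic surface of negative curvature or a manifold of constant negative curvature of any dimension $\geq2$.
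\end{enumerate}
We fix an orthonormal basis of $L^2(M)$ of the form
$$
e_k=e^{-i\nu_0\cdot x_0}\,e^1_{k_1}(x_1)\cdots e^N_{k_N}(x_N),\qquad \triangle_\ell\, e^\ell_{k_\ell}=\nu_\ell^2\,e^\ell_{k_\ell}.
$$
The \emph{frequency vector} of $e_k$ is $\nu(k)=(\nu_0,\dots,\nu_N)\in\R^m\times[0,+\infty)^N$, and $\triangle e_k=|\nu(k)|^2e_k$.

For $\ell\geq1$, let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM_\ell$, and let $\gamma_\rho$ be the geodesic with initial vector $\rho$. It extends holomorphically to a strip, with values in a complexification of $M_\ell$. For $\tau_*>0$ small, the points $\gamma_\rho(i\tau)$ with $0\leq\tau<\tau_*$ form a complex neighborhood $\T_\ell$ of $M_\ell$, the \emph{Grauert tube}, and $(\rho,\tau)\in SM_\ell\times(0,\tau_*)$ are coordinates on $\T_\ell\setminus M_\ell$ (see \cite{GS,LS}). We set
$$
\T=(\C^m/\Gamma_0)\times\T_1\times\dots\times\T_N,\qquad y(z)=(\Im z_0,\tau_1,\dots,\tau_N)\in\R^{m+N}.
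$$
All the functions $e_k$ extend holomorphically to $\T$ (see Appendix \ref{app_tube}).

\subsection{Main results}
Let $\mathcal E_\delta(\lambda)$ be the span of the $e_k$ with $(1-\delta)\lambda\leq|\nu(k)|\leq\lambda$. It contains all eigenfunctions of eigenvalue $\lambda^2$.

\begin{theorem}\label{thm1}
Under \ref{P}, for every $\eps>0$ there exist $\delta>0$ and $\lambda_0$ such that, for all $\lambda\geq\lambda_0$ and all $u\in\mathcal E_\delta(\lambda)$ with $\|u\|_{L^2}=1$:
\begin{enumerate}[label=(\roman*)]
\item\label{i1} $\vol\{|u|\leq e^{-\eps\lambda}\}\leq\eps$. In particular, $\int_\omega|u|^2\geq\eps e^{-2\eps\lambda}$ whenever $\vol(\omega)\geq2\eps$.
\item\label{i2} The vanishing order of $u$ at any point of $M$ is at most $\eps\lambda$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Under \ref{P}, for all $T,\eps>0$ and every $\omega\subset M$ of positive measure, there exists $C>0$ such that
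$$
\|e^{-\eps\sqrt\triangle}f\|_{L^2(M)}^2\leq C\int_0^T\|e^{it\triangle}f\|^2_{L^2(\omega)}\,dt\qquad\forall f\in L^2(M).
$$
By duality, every real-analytic initial datum of the Schr\"odinger equation can be steered to zero by a control in $L^2((0,T)\times\omega)$.
\end{corollary}

Both statements come from an exact formula for logarithmic QLs. Consider $h_j\to0^+$ and finite sums $u_j=\sum_kc_{j,k}e_k$ satisfying:
\begin{enumerate}[label=$\bf (W)$,leftmargin=1.2cm]
\item\label{W} (Thin window) The sequence $h_j\log\|u_j\|_{L^2}$ is bounded, and there exists $E\geq0$ such that $h_j|\nu(k)|\to E$, uniformly over the indices $k$ with $c_{j,k}\neq0$.
\end{enumerate}
The functions
$$
\Lambda_j(y)=h_j\max_k\big(\log|c_{j,k}|+\nu(k)\cdot y\big),\qquad y\in\R^{m+N},
$$
are convex, uniformly Lipschitz and bounded at $0$. Along a subsequence they converge to a convex function $\Lambda$, which we call the \emph{profile}.

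\begin{theorem}\label{thm2}
Under \ref{P} and \ref{W}, if $\Lambda_j\to\Lambda$, then
$$
h_j\log|u_j(z)|\longrightarrow\Lambda(y(z))\qquad\text{in }L^1_{\rm loc}(\T).
$$
Consequently, by the Poincar\'e--Lelong formula, the normalized currents of integration $h_j[u_j=0]$ converge to $\frac i\pi\partial\bar\partial(\Lambda\circ y)$.
\end{theorem}

The upper bound in Theorem \ref{thm2} is the triangle inequality. The theorem says that this bound is attained, whatever the phases of the coefficients. In particular the limit does not depend on the position or on the direction in any of the curved factors.

Theorem \ref{thm2} is proved in Section \ref{sec_proof2}. Theorem \ref{thm1} and Corollary \ref{cor} are deduced from it in Section \ref{sec_proof1}.

\subsection{Comments on the assumptions}
A round sphere cannot be allowed as a factor, because the highest weight spherical harmonics are exponentially small away from a great circle.

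The width $o(\lambda)$ of the window cannot be increased. Fix $\delta>0$, set $\mu=(1-\delta/2)\lambda$ and $g(s)=e^{-(s-\mu)^2/\lambda}+e^{-(s+\mu)^2/\lambda}$, and apply $g(\sqrt\triangle)$ to a Dirac mass. The result is exponentially close to $\mathcal E_\delta(\lambda)$. By finite speed of propagation, it is exponentially small outside a ball. Letting $\delta\to0$ slowly, one also sees that, in the class \ref{W}, the exponent $o(\lambda)$ cannot be replaced by any prescribed sublinear function.

For true eigenfunctions one expects more, and we do not prove that QLs have full support under \ref{P}. The analogous statement is false in the usual model of quantum chaos: Kim \cite[Theorem 1.4]{Kim} found eigenfunctions of the tensor square of a cat map whose limit is carried by two transversal subtori.

\subsection{Comments on earlier results and on the method}
Lower bounds on open sets that are uniform in $\lambda$ are known for flat tori (see \cite{AM}) and for a single negatively curved surface (see \cite{DJ,DJN}). On a single hyperbolic manifold, Kim and Miller \cite{KM} proved that the support of a microlocal QL contains the cosphere bundle of a totally geodesic submanifold of dimension at least two. On products, \cite{HPT} requires minimal multiplicity. For the square of a hyperbolic surface, or for its product with an arbitrary circle, we know of no earlier improvement of \eqref{general} valid for all eigenfunctions and all open sets.

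Logarithmic limits on Grauert tubes were studied by Zelditch \cite{Z1}, who computed them along a subsequence of density one when the geodesic flow is ergodic. In \cite{Z2} he treated all \emph{joint} eigenfunctions on certain locally symmetric spaces. The geodesic flow of a product is not ergodic, and the difficulty here comes from eigenfunctions that are not joint.

Our proof studies the closed set $K$ where the triangle inequality is sharp. The main steps are the following.
\begin{itemize}
\item The convexity of $\Lambda$ allows us to choose a level $y$, and a flow preserving $K$, for which one factor expands strictly faster than suitable periodic orbits of all the others.
\item By induction on $N$, the set $K$ projects onto the phase space of the other factors. We may therefore place them on those periodic orbits, where they can be frozen.
\item In the fast factor, a boundary point of $K$ in an unstable leaf forces a whole stable horocycle into $K$. A dynamical argument then shows that $K$ is everything.
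\end{itemize}
Several ideas are borrowed. Playing stable holes against unstable ones is the strategy of \cite{DJ,DJN}, and the use of a fastest direction comes from \cite{DJe}. In place of the fractal uncertainty principle used there, we use a form of Kashiwara's watermelon theorem, proved by subharmonicity as in \cite{Sj}. Lemma \ref{lem_eik} is a variant of Zerner's theorem \cite{Zer}, and Section \ref{sec_prop} uses the standard comparison argument for viscosity solutions.

\section{Preliminary results}
The classical facts (A1)--(A6) used below are stated in the Appendix. The notation $a\asymp b$ means that $a/b$ lies between two positive constants.

\subsection{One time variable for each factor}
For $s=(s_0,\dots,s_N)\in\C^m\times\C^N$ and $z\in\prod_{\ell\geq1}\T_\ell$, we set
$$
U_j(s,z)=\sum_kc_{j,k}\,e^{-i\nu_0\cdot s_0}\prod_{\ell=1}^N\cos(\nu_\ell s_\ell)\,e^\ell_{k_\ell}(z_\ell).
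$$
Thus $U_j$ is even in $s_\ell$ and $(\partial_{s_\ell}^2+\triangle_\ell)U_j=0$ for each $\ell\geq1$, and $U_j=u_j$ when $s_1=\dots=s_N=0$. We write
$$
s=-t+i\sigma,\qquad y(s,z)=(\sigma_0,|\sigma_1|+\tau_1,\dots,|\sigma_N|+\tau_N).
$$
The number of terms is polynomial in $1/h_j$. By (A1) and (A5), a subsequence of $h_j\log|U_j|$ therefore converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi$, and
\begin{equation}\label{upper}
\Phi(s,z)\leq\Lambda(y(s,z)).
\end{equation}

\begin{proposition}\label{prop_main}
Under \ref{P} and \ref{W}, equality holds everywhere in \eqref{upper}.
\end{proposition}

This implies Theorem \ref{thm2}. Indeed, let $\phi\leq\Lambda\circ y$ be a plurisubharmonic limit of a subsequence of $h_j\log|u_j|$, and suppose that $\phi(z)<c<\Lambda(y(z))$ at some point $z\in\T$. By (A1), $|u_j|\leq e^{c/h_j}$ on a fixed neighborhood of $z$ for $j$ large. On a smaller neighborhood, the Cauchy estimates give
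$$
|\triangle_1^{n_1}\cdots\triangle_N^{n_N}u_j|\leq e^{c/h_j}\prod_\ell C^{2n_\ell}(2n_\ell)!\,.
$$
Expanding the cosines, we get $|U_j|\leq2^Ne^{c/h_j}$ there, for $s_1,\dots,s_N$ small. This contradicts the proposition.

We denote by $g_\ell^*$ the holomorphic extension of the co-metric of $M_\ell$, seen as a quadratic form.

\begin{lemma}\label{lem_eik}
Let $\ell\geq1$, and fix all variables except $(s_\ell,z_\ell)$. Let $\Psi(s_\ell,z_\ell)$ be real and $C^1$. At any finite local maximum of $\Phi-\Psi$, we have $(\partial_{s_\ell}\Psi)^2=g_\ell^*(\partial_{z_\ell}\Psi)$.
\end{lemma}

\begin{proof}
Adding a quadratic term to $\Psi$, we make the maximum strict.

Suppose first that $\Psi$ depends on all the variables and that the maximum, at a point $p$, is taken in all of them. By (A1), $|U_j|e^{-\Psi/h_j}$ reaches its maximum over a small ball around $p$ at points $p_j\to p$. The functions $V_j(Z)=U_j(p_j+h_jZ)/U_j(p_j)$ satisfy $V_j(0)=1$ and
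$$
|V_j(Z)|\leq\exp\big(2\Re(\partial\Psi(p)\cdot Z)+o(1)\big)
$$
locally uniformly. By the theorems of Montel and Liouville, $V_j\to e^{2\partial\Psi(p)\cdot Z}$. Passing to the limit in $h_j^2(\partial^2_{s_\ell}+\triangle_\ell)U_j=0$ gives the identity.

In the general case, add to $\Psi$ the squared distance of the other variables to their fixed values, multiplied by $R$. We obtain local maxima in all the variables, which converge to the given point as $R\to+\infty$. The added term does not appear in the identity, which passes to the limit.
\end{proof}

\subsection{On a negatively curved factor}\label{sec_geom}
Here we fix $\ell\geq1$ and omit it from the notation. Let $d+1$ be the dimension, $X$ the generator of $\varphi_t$, $\pi$ the projection to the base, and $W^u(\rho)$, $W^s(\rho)$ the strong unstable and stable leaves.

We identify the normal spaces to $\gamma_\rho$ with $\R^d$ by parallel transport. Under \ref{P} the Jacobi equation is scalar. The normal Jacobi fields along $\gamma_\rho$ are
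$$
Y(t)=J_+(t)\,x+J_-(t)\,\xi,\qquad x,\xi\in\R^d,\qquad J_\pm(t)=\exp\Big(\pm\int_0^t\kappa_\pm(\varphi_{t'}\rho)\,dt'\Big),
$$
where $\kappa_\pm$ are positive H\"older functions. We regard $(x,\xi)$ as a tangent vector at $\rho$, with unstable component $x$ and stable component $\xi$. The Wronskian $\mathcal W=J_+'J_--J_+J_-'$ equals $\kappa_+(\rho)+\kappa_-(\rho)$, and $J_+J_-\asymp1$. We set
$$
D_\rho(t)=\max(J_+(t),J_-(t))\asymp\|d\varphi_t(\rho)\|.
$$
We use the following standard properties (see \cite{FH}), together with the local product structure.
\begin{enumerate}[label=(H\arabic*),leftmargin=1.2cm]
\item\label{H1} If two unit speed geodesics of the universal cover are $\eta$-close at times $0$ and $T$, with $|T|\geq1$, then their tangent vectors are $C\eta$-close in between. On this interval their functions $J_\pm$ agree up to a bounded factor, which tends to $1$ as $\eta\to0$, uniformly in $T$.
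\item\label{H2} If $\rho'=\exp_\rho Y$ for the Sasaki metric and $D_\rho(T)|Y|$ is small, then $\varphi_t\rho'$ is within $C(D_\rho(t)|Y|)^2$ of $\exp_{\varphi_t\rho}(d\varphi_tY)$, for all $t$ between $0$ and $T$. (The quadratic error made at time $t'$ is amplified by $O(D_\rho(t)/D_\rho(t'))$, and these errors sum geometrically.)
\item\label{H3} Every strong stable or unstable leaf is dense.
\item\label{H4} Let $\chi>0$ be the infimum of the Lyapunov exponents of the closed geodesics, and let $\eps>0$. By the specification property, $D_\rho(t)\geq c_\eps e^{(\chi-\eps)|t|}$ for all $\rho$ and $t$, and the periodic points with exponent less than $\chi+\eps$ are dense.
\end{enumerate}

The Jacobi equation gives $J_\pm(t+i\tau)=J_\pm(t)\big(1\pm i\tau\kappa_\pm(\varphi_t\rho)+O(\tau^2)\big)$. We take $\tau_*$ small. Then, locally uniformly in $\tau\in(0,\tau_*)$, the function
$$
A_\rho(t)=\mathcal W\,\Im\frac{J_+}{J_-}(t+i\tau)
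$$
satisfies
\begin{equation}\label{Asize}
A_\rho(t)\asymp J_+(t)^2,\qquad A_\rho'(t)=\mathcal W^2\,\Im\big(J_-(t+i\tau)^{-2}\big)\asymp J_+(t)^2 .
\end{equation}

\begin{lemma}\label{lem_tube}
\begin{enumerate}[label=(\alph*)]
\item\label{ta} Let $\Psi$ be a real $C^1$ function near $\gamma_\rho(t+i\tau)$. Write its derivative at this point along $d\varphi_t(x,\xi)$ as $p\cdot x+q\cdot\xi$. Then $g^*(2i\partial\Psi)=(\partial_\tau\Psi+iX\Psi)^2+Q$, where $Q$ is quadratic in $(p,q)$ and
\begin{equation}\label{Q}
|Q|\leq C\Big(\frac{|p|^2}{J_+(t)^2}+|q|^2J_+(t)^2\Big),\qquad
\Im Q=\frac{A_\rho'(t)}{A_\rho(t)^2}|p|^2+O\big(|p||q|+|q|^2J_+(t)^2\big).
\end{equation}
\item\label{tb} Let $n\in\R^d$ be a unit vector. Write $Z\in\C$ as $Z=x\,(J_+/J_-)(i\tau)+\xi$ with $x,\xi\in\R$, so that $x\asymp\Im Z$. There is a holomorphic curve through $\gamma_\rho(i\tau)$ whose coordinates satisfy, for some $c\in\C$ and uniformly in $\rho$ and $n$,
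$$
\rho(Z)=\exp_\rho\big((xn,\xi n)+O(|Z|^2)\big),\qquad \tau(Z)=\tau+\Re(cZ^2)+\tfrac12A_\rho(0)x^2+O(|Z|^3).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The tangent space at $\gamma_\rho(t+i\tau)$ is the sum of $\C\dot\gamma$ and of its orthogonal complement $H\simeq\C^d$ for the complexified metric, and $g(\dot\gamma,\dot\gamma)=1$. We have $2i\partial\Psi(\dot\gamma)=\partial_\tau\Psi+iX\Psi$. The vector $d\varphi_t(x,\xi)$ corresponds to $J_+x+J_-\xi\in H$, with $J_\pm$ evaluated at $t+i\tau$. Since $d\Psi=\Im(2i\partial\Psi)$, the restriction of $2i\partial\Psi$ to $H$ is
$$
\varpi=\frac{p}{J_-\Im(J_+/J_-)}+\frac{q}{J_+\Im(J_-/J_+)}.
$$
Then $Q=\varpi\cdot\varpi$, and \eqref{Q} follows from \eqref{Asize}.

For $\Psi=\tau$ this computation gives $2i\partial\tau=g(\dot\gamma,\cdot)$. The restriction of this form to a level set of $\tau$ is the canonical contact form $\vartheta$. Hence $2i\partial\bar\partial\tau=-d\vartheta$ on $H$, where $d\vartheta(Y_1,Y_2)=Y_1'\cdot Y_2-Y_2'\cdot Y_1$.

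In one of finitely many holomorphic charts, take the straight line with tangent vector $J_-(i\tau)n\in H$. Set $a=\Im(J_+/J_-)(i\tau)$. The directions $Z=1$ and $Z=i$ correspond to the Jacobi fields $J_-n$ and $a^{-1}J_+n+\mathrm{Cst}\,J_-n$. So $\tau(Z)$ has zero gradient at $0$, and its Laplacian there is $\mathcal W/a$. Since $\Im Z=ax$, this is also the Laplacian of $\frac12A_\rho(0)x^2$.
\end{proof}

The same coefficient $A_\rho$ appears in \ref{ta} and in \ref{tb}. Section \ref{sec_edge} depends on this equality.

\section{Proof of Theorem \ref{thm2}}\label{sec_proof2}
We prove Proposition \ref{prop_main} by induction on $N$, for all sequences satisfying \ref{W}. It is trivial when $m=N=0$. We use the coordinates $(t,\sigma,\rho,\tau)$, with the convention $\tau_0=0$. When all $\sigma_\ell$, $\ell\geq1$, are positive, we have $y=\sigma+\tau$.

The induction hypothesis is used only in the following lemma.

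\begin{lemma}\label{lem_proj}
Let $\ell\geq1$, and fix all variables except $\rho_\ell$, with $\sigma_\ell>0$ and $\tau_\ell>0$. Then $\max_{\rho_\ell}\Phi=\Lambda(y)$.
\end{lemma}

\begin{proof}
Otherwise, by (A1), $|U_j|\leq e^{(\Lambda(y)-\eps)/h_j}$ for some $\eps>0$, for all $\rho_\ell$, and for the variables of the other factors in a fixed neighborhood $\mathcal N$ of their values.

Let $k$, depending on $j$, realize the maximum in $\Lambda_j(y)$. Let $u_j'$ be the coefficient of $e^\ell_{k_\ell}$ in $u_j$, which is a function on the product of the other factors. Along a subsequence, $h_j\nu_\ell(k)$ has a limit $\bar\nu$, and $u_j'$ satisfies \ref{W}, with a profile $\Lambda'$ and a limit $\Phi'$. If $y'$ denotes $y$ without its $\ell$-th component, the choice of $k$ gives $\Lambda'(y')\geq\Lambda(y)-\bar\nu y_\ell$.

On the other hand, $|\cos(\nu s_\ell)|\geq ce^{\nu\sigma_\ell}$ for all $\nu\geq0$. So (A5) gives $\Phi'\leq\Lambda(y)-\eps-\bar\nu y_\ell$ on $\mathcal N$. This contradicts the induction hypothesis.
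\end{proof}

\subsection{Choice of a level and of a flow}\label{sec_level}
Assume by contradiction that \eqref{upper} is strict somewhere. It is then strict on an open set. By evenness, there exist $t^0$, $\rho^0$, $\tau^0$, with $\tau^0_\ell>0$ for $\ell\geq1$, and an open ball $O\subset\{y\mid y_\ell>\tau^0_\ell\ \forall\ell\geq1\}$, such that
\begin{equation}\label{hole}
\Phi(t^0,y-\tau^0,\rho^0,\tau^0)<\Lambda(y)\qquad\forall y\in O.
\end{equation}

The convex function $\Lambda$ is $E$-Lipschitz. Its points of differentiability form a $G_\delta$ set $\mathcal D$ of full measure, on which $\nabla\Lambda$ is continuous. At $y\in\mathcal D$, the vector $\nabla\Lambda(y)$ is the limit of $h_j\nu(k)$, where $k$ realizes the maximum in $\Lambda_j(y)$. Hence $|\nabla\Lambda|=E$, and $\partial_\ell\Lambda\geq0$ for $\ell\geq1$. Convexity and the Lipschitz bound then give
\begin{equation}\label{ray}
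\Lambda(y+a\nabla\Lambda(y))=\Lambda(y)+aE^2\qquad\forall y\in\mathcal D\quad\forall a\geq0.
\end{equation}
We shrink $O$ so that the span $F$ of $\nabla\Lambda(O\cap\mathcal D)$ has the least possible dimension. Then:
\begin{enumerate}[label=(F\arabic*),leftmargin=1.2cm]
\item\label{F1} In $O$, the function $\Lambda$ is constant in the directions of $F^\perp$.
\item\label{F2} For every vector $k\notin F^\perp$, we have $k\cdot\nabla\Lambda\neq0$ on a relatively open and dense subset of $O\cap\mathcal D$.
\end{enumerate}

\paragraph{The case $N=0$.}
By \ref{F2} and the Baire theorem, there exists $y^*\in O\cap\mathcal D$ such that $v=\nabla\Lambda(y^*)$ is orthogonal to no nonzero vector of the dual lattice lying in $F$. This means that $\R v+F^\perp$ is dense in $M_0$.

Take $a>0$ with $y^0=y^*+av\in O$. The closed set $K=\{t\in M_0\mid\Phi(-t+iy^0)=\Lambda(y^0)\}$ is nonempty, by (A1) and Parseval's identity. Let $t\in K$, and let $\beta=v$ or $\beta\in F^\perp$. By \eqref{ray} and \ref{F1}, the subharmonic function
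$$
Z\mapsto\Phi(-t+iy^0+Z\beta)-\Lambda(y^0)-(v\cdot\beta)\Im Z
$$
is nonpositive in a strip around $\R$. It vanishes at $0$, hence identically. So $K$ is invariant under $\R v+F^\perp$, and $K=M_0$. This contradicts \eqref{hole}.

\paragraph{The case $N\geq1$.}
Let $\mathbf e_\ell$ be the coordinate vector of $y_\ell$, for $\ell\geq1$. We claim that $\mathbf e_\ell\notin F^\perp$. Otherwise, start from a point as in \eqref{hole} and let only $(s_\ell,z_\ell)$ vary. By \ref{F1}, $\Phi\leq\Lambda(y)$ on a connected neighborhood of $\{s_\ell\}\times\{\tau_\ell=\tau_\ell^0\}$. Equality holds at some point by Lemma \ref{lem_proj}, hence everywhere by the maximum principle. This contradicts \eqref{hole}.

Let $\chi_\ell$ be given by \ref{H4}. We apply \ref{F2} to the vectors $\mathbf e_\ell$, and to those of the vectors $\chi_\ell\mathbf e_\ell-\chi_{\ell'}\mathbf e_{\ell'}$, $\ell\neq\ell'$, that are not in $F^\perp$. We get a ball $O'\subset O$ in which $\nabla\Lambda$ is orthogonal to none of them.

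Let $y^*$ maximize $\Lambda-C_0|\cdot-y'|^2$, where $y'$ is the center of $O'$. For $C_0$ large, $y^*\in O'\cap\mathcal D$. The vector $v=\nabla\Lambda(y^*)$ satisfies $v_\ell>0$ for $\ell\geq1$, and
\begin{equation}\label{parab}
\Lambda(y^*+y)\leq\Lambda(y^*)+v\cdot y+C_0|y|^2\qquad\forall y.
\end{equation}
Choose $r_0>0$ with $B(y^*,3r_0)\subset O$, and set
$$
a=\frac{r_0}E,\qquad y^0=y^*+av,\qquad\sigma^0=y^0-\tau^0,\qquad\mu_0=\frac12\min_{\ell\geq1}\chi_\ell v_\ell,\qquad L_0=\frac\pi{\mu_0}.
$$
For a generic small $e\in F^\perp$, with $|e|\max(a,L_0)\leq r_0$, the vector $\beta=v+e$ satisfies $\beta_\ell>v_\ell/2$, and the numbers $\chi_\ell\beta_\ell$, $\ell\geq1$, are distinct. After relabeling,
\begin{equation}\label{fast}
\chi_1\beta_1>\mu_0,\qquad\chi_1\beta_1>\chi_\ell\beta_\ell\quad\forall\ell\geq2.
\end{equation}
Let $-a\leq\varsigma\leq L_0$ and $|y|\leq r_0$. The Lipschitz bound gives
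$$
\Lambda(y^0+\varsigma\beta+y)\leq\Lambda(y^*+\varsigma e+y)+(a+\varsigma)E^2.
$$
Using \ref{F1}, \eqref{ray}, \eqref{parab} and $v\cdot e=0$, we obtain
\begin{equation}\label{strip}
\Lambda(y^0+\varsigma\beta+y)\leq\Lambda(y^0)+v\cdot(\varsigma\beta+y)+C_0|y|^2 .
\end{equation}

\subsection{The defect function}
Translating the variables $t_\ell$, we assume that $t^0_\ell=0$ for $\ell\geq1$. Let $\varrho^2=|\sigma-\sigma^0|^2+|\tau-\tau^0|^2$. For a small fixed $\varrho_0>0$, we define
\begin{equation}\label{defw}
w(t,\rho)=\max_{\varrho\leq\varrho_0}\Big[\Phi(t,\sigma,\rho,\tau)-\Lambda(y^0)-v\cdot(\sigma+\tau-y^0)-(2C_0+1)\varrho^2\Big].
\end{equation}
By \eqref{strip}, the bracket is at most $-\varrho^2$. Hence $w$ is upper semicontinuous and nonpositive, and $w(t,\rho)=0$ if and only if $\Phi(t,\sigma^0,\rho,\tau^0)=\Lambda(y^0)$. We consider the compact set
$$
K=\Big\{(t_0,\rho)\in M_0\times\prod_{\ell\geq1}SM_\ell\ \Big|\ w(t_0,0,\dots,0,\rho)=0\Big\}.
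$$
By \eqref{hole}, its complement is nonempty.

\begin{lemma}\label{lem_persist}
For every compact set $\mathcal C$ disjoint from $K$, there exists $c>0$ such that
$$
w\big((t_0,0,\dots,0)+T\beta,\rho\big)\leq-c\,e^{-\mu_0|T|}\qquad\forall(t_0,\rho)\in\mathcal C\quad\forall T\in\R.
$$
\end{lemma}

\begin{proof}
By upper semicontinuity, there exist $c_1,r_1>0$ such that the left-hand side is at most $-c_1$ for $|T|\leq r_1$. Fix $(\sigma,\tau)$. In the bracket of \eqref{defw}, replace $s$ by $s+Z\beta$ in all terms except the last one. We get a subharmonic function of $Z$. It is nonpositive for $-a<\Im Z<L_0$ by \eqref{strip}, and it is at most $-c_1$ on $[-r_1,r_1]$. We apply (A2) and take the maximum over $(\sigma,\tau)$.
\end{proof}

\subsection{Propagation in one factor}\label{sec_prop}
In this section we fix $\ell\geq1$ and all variables of $w$ except $(t_\ell,\rho_\ell)$, which we denote by $(t,\rho)$. No constant will depend on the fixed variables. We work on the universal cover of $M_\ell$, and $A_\rho$ and $Q$ are computed at $\tau=\tau^0_\ell$.

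\begin{lemma}\label{lem_visc}
Let $\psi(t,\rho)$ be $C^1$. Let $Q$ be associated with it by Lemma \ref{lem_tube}, and let $|d^\perp\psi|$ be the norm of its differential on normal Jacobi fields. If $w-\psi$ has a local maximum at a point where $w\geq-\theta$, with $\theta$ small enough, then at this point
$$
\Big|(\partial_t+X)\psi+\frac{\Im Q}{2v_\ell}\Big|\leq\mathcal R(\psi):=C\big(\sqrt\theta+|X\psi|+|d^\perp\psi|^2\big)\,|d^\perp\psi|^2.
$$
\end{lemma}

\begin{proof}
The maximum in \eqref{defw} is reached at some $(\sigma,\tau)$ with $\varrho\leq\sqrt\theta<\varrho_0$. We apply Lemma \ref{lem_eik} to $\Psi=\psi+v\cdot(\sigma+\tau)+(2C_0+1)\varrho^2$. With
$$
P_1=\partial_{\sigma_\ell}\Psi-i\partial_t\psi,\qquad P_2=\partial_{\tau_\ell}\Psi+iX\psi,
$$
we obtain $P_1^2-P_2^2=\tilde Q$, where $\tilde Q$ is computed at $\tau_\ell$. Thus $\tilde Q=Q+O(\sqrt\theta\,|d^\perp\psi|^2)$ and $\tilde Q=O(|d^\perp\psi|^2)$.

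Both $P_1$ and $P_2$ have real part $v_\ell+O(\sqrt\theta)$. Hence $P_1-P_2=\tilde Q/(P_1+P_2)=O(|d^\perp\psi|^2)$, and then $P_1+P_2=2v_\ell+O(\sqrt\theta+|X\psi|+|d^\perp\psi|^2)$. It remains to take the imaginary part of $P_1-P_2$.
\end{proof}

Let $W^u_\eta(\rho)$ be the set of points of $W^u(\rho)$ whose base point is within $\eta$ of $\pi\rho$.

\begin{proposition}\label{prop_decay}
Write $D=D_\rho(T)$.
\begin{enumerate}[label=(\alph*)]
\item\label{crude} There exist $c,\eta_0>0$ with the following property. Let $|T|\geq1$, $\eta\leq\eta_0$ and $0<\theta\leq c\eta^2/D^2$. If $w(t+T,\cdot)\leq-\theta$ on the ball $B(\varphi_T\rho,\eta)$, then $w(t,\rho)\leq-\theta/2$.
\item\label{sharp} For every $\eps>0$ there exists $\eta_\eps>0$, and for every $\delta>0$ there exists $T_{\eps,\delta}$, with the following property. Let $\eta\leq\eta_\eps$, $T\geq T_{\eps,\delta}$ and $\theta=v_\ell A_\rho(0)\eta^2/D^2$. If $w(t+T,\cdot)\leq-\theta$ on the $\delta$-neighborhood of $W^u_\eta(\varphi_T\rho)$, then $w(t,\rho)\leq-(1-\eps)\theta/2$.
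\end{enumerate}
\end{proposition}

\begin{proof}
We may take $t=0$. We first assume that $T>0$.

\emph{A comparison inequality.} Let $G_0$ be $C^1$ and compactly supported, with $0\leq G_0\leq\theta$, and let $G_t=G_0\circ\varphi_{-t}$. Assume that $w(T,\cdot)\leq-\theta$ on the support of $G_T$. Set
$$
\mathcal H(t)=\max\Big(\frac{\Im Q}{2v_\ell}+\mathcal R\Big)\geq0,
$$
where $Q$ and $\mathcal R$ are computed for $G_t$, and the maximum is over the unit tangent bundle. We claim that
\begin{equation}\label{compare}
w(0,\cdot)+G_0\leq\int_0^T\mathcal H(t)\,dt .
\end{equation}
For $\alpha>0$, let $m(t)=\int_t^T\mathcal H+\alpha/(1+t)$ on $(-1,T]$. Suppose that $w+G_t-m$ has a positive supremum. It is then reached at some $t\in(-1,T)$, at a point where $w\geq-\theta$. Lemma \ref{lem_visc} with $\psi=m-G_t$ gives $m'(t)\geq-\mathcal H(t)$, which is false. Letting $\alpha\to0$, we get \eqref{compare}.

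For a point $\rho'$, write $dG_0(x,\xi)=p\cdot x+q\cdot\xi$ at $\rho'$. Since $G_t$ is transported by the flow, the same pair $(p,q)$ enters \eqref{Q} at $\varphi_t\rho'$ for every $t$. The first bound in \eqref{Q} also holds for $|d^\perp G_t|^2$.

\emph{Proof of \ref{crude}.} Let $f:[0,+\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,+\infty)$. Take
\begin{equation}\label{G0}
G_0(\rho')=\theta\,f\Big(\frac{d(\pi\varphi_T\rho',\pi\varphi_T\rho)}{\eta}\Big)\,f\Big(\frac{d(\pi\rho',\pi\rho)}{L\eta}\Big)
\end{equation}
with $L=1$. By \ref{H1}, $G_T$ is supported in $B(\varphi_T\rho,C\eta)$, and
$$
|p|\leq C\theta D/\eta,\qquad|q|+|XG_0|\leq C\theta/\eta.
$$
Since $J_+$ grows exponentially, \eqref{Q} gives $\int_0^T\mathcal H\leq C\theta^2D^2/\eta^2$, which is at most $\theta/2$ if $c$ is small. We conclude by \eqref{compare}, after replacing $\eta$ with $\eta/C$. For $T<0$ the proof is the same, with time reversed, $\Im Q$ replaced by $|Q|$, and the roles of $p$ and $q$ exchanged.

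\emph{Proof of \ref{sharp}.} We now take $|f'|\leq1+\eps$ and $L=1/\eps$. Let $\mathsf b$ be the Busemann function that vanishes on $\pi W^u(\varphi_T\rho)$ and whose gradient describes the corresponding weak unstable leaf. We multiply \eqref{G0} by a third factor $f\big(|\mathsf b(\pi\varphi_T\rho')|/(c\delta)\big)$, with $c$ a small constant.

On the support of $G_0$, the point $\rho'$ is $CL\eta$-close to $\rho$. By the local product structure, $\varphi_T\rho'$ then makes an angle $O(e^{-cT})$ with $\nabla\mathsf b$. This has two consequences for $T$ large. First, $G_T$ is supported in the $\delta$-neighborhood of $W^u_\eta(\varphi_T\rho)$. Second, the derivative of the third factor along a normal Jacobi field $Y$ is $O(\delta^{-1}e^{-cT}|Y(T)|)$. Therefore
$$
|dG_0(Y)|\leq\frac\theta\eta\big((1+2\eps)|Y(T)|+2\eps|Y(0)|\big).
$$
By \ref{H1}, for $\eta$ small and $T$ large, this yields
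$$
|p|\leq(1+4\eps)\theta D/\eta,\qquad|q|\leq3\eps\theta/\eta .
$$
Moreover, $\sqrt\theta+|XG_t|+|d^\perp G_t|^2\leq\eps$ for $0\leq t\leq T$.

The function $A_{\rho'}'(t)/A_{\rho'}(t)^2$ is positive, continuous in $\rho'$, and $O(e^{-ct})$ by \eqref{Asize}. So, for $\eta$ small, the integral over $t\geq0$ of its maximum on the support of $G_0$ is at most
$$
\int_0^{+\infty}\frac{A_\rho'}{A_\rho^2}\,dt+\eps=\frac1{A_\rho(0)}+\eps.
$$
Using \eqref{Q}, we get
$$
\int_0^T\mathcal H\leq\frac{\theta^2D^2}{\eta^2}\Big(\frac1{2v_\ell A_\rho(0)}+C\eps+\frac{CT}D\Big)\leq(1+C\eps)\frac\theta2 .
$$
We conclude by \eqref{compare}, after renaming $\eps$.
\end{proof}

By Item \ref{crude} and upper semicontinuity, the set $\{w=0\}$ is invariant under each map $(t_\ell,\rho_\ell)\mapsto(t_\ell+T,\varphi_T\rho_\ell)$. This holds for $|T|\geq1$, and then for all $T$ by composition. Together with Lemma \ref{lem_persist}, it shows that $K$ is invariant under the flow
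$$
\psi_T(t_0,\rho_1,\dots,\rho_N)=(t_0-T\beta_0,\ \varphi_{T\beta_1}\rho_1,\dots,\varphi_{T\beta_N}\rho_N).
$$

\subsection{A boundary point produces a horocycle}\label{sec_edge}
We write points as $(\rho_1,b)$, with $b=(t_0,\rho_2,\dots,\rho_N)$, and we set $K_b=\{\rho_1\mid(\rho_1,b)\in K\}$. By Lemma \ref{lem_proj}, every $K_b$ is nonempty.

The complement of $K$ is open and nonempty. By \ref{H4} and \eqref{fast}, we can therefore choose $b^0$ such that
\begin{equation}\label{b0}
K_{b^0}\neq SM_1,
\end{equation}
and such that its components $\rho_\ell$, $\ell\geq2$, are periodic, with exponents $\chi_\ell'$ satisfying
$$
\mu:=\max(\mu_0,\chi_2'\beta_2,\dots,\chi_N'\beta_N)<\chi_1\beta_1 .
$$
Let $\B$ be the closure of the orbit of $b^0$. The flow on $\B$ is a linear flow on a torus, and it is minimal.

The \emph{stable horocycle} through $\rho\in SM_1$ with direction $n$ is the curve in $W^s(\rho)$ lying over the straight line of the horosphere that is tangent to $n$. For a surface it is the whole leaf. The flow $\varphi_t$ maps it to the stable horocycle whose direction is the parallel transport of $n$. Exterior normals are defined in (A6).

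\begin{proposition}\label{prop_edge}
Let $b\in\B$ and $\rho\in K_b$, and let $n$ be a unit exterior normal at $\rho$ to $K_b\cap W^u(\rho)$, inside the leaf $W^u(\rho)$. Assume that, along a sequence $T\to+\infty$, we have $\psi_{-T}(\rho,b)\to(\rho^-,b^-)$, and that the parallel transport of $n$ tends to $n^-$. Then $K_{b^-}$ contains the stable horocycle through $\rho^-$ with direction $n^-$.
\end{proposition}

\begin{proof}
Suppose that a point $\hat\rho^-$ of this horocycle, at signed arclength $\xi_0$, is not in $K_{b^-}$. Then $\xi_0\neq0$. We set $S=\beta_1T$, and we still write $n$ for the parallel transports of $n$.

\emph{Step 1: freezing the other factors.} With $b=(t_0,\rho_2,\dots,\rho_N)$, let $\tilde w(t_1,\rho_1)$ be the function obtained from $w$ by keeping this value of $t_0$ and by fixing the variables of each factor $\ell\geq2$ at
$$
\big(-T\beta_\ell/2,\ \varphi_{-T\beta_\ell/2}\,\rho_\ell\big).
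$$
By invariance, $\tilde w(t,\varphi_t\rho)=0$ for all $t$.

Let $\mathcal C^+\subset SM_1\setminus K_b$ and $\mathcal C^-\subset SM_1\setminus K_{b^-}$ be compact. Their products with small closed balls around $b$ and $b^-$ are disjoint from $K$. We apply Lemma \ref{lem_persist} to these products, at times $0$ and $-T$ respectively. In both cases this bounds $w$ at points whose torus coordinate is $t_0$. We then apply Proposition \ref{prop_decay}\ref{crude} to the factors $2,\dots,N$ in turn, with times $\pm T\beta_\ell/2$, for which $D^2\asymp e^{\chi_\ell'\beta_\ell T}$. For $T$ large, we obtain
\begin{equation}\label{deep}
\tilde w(0,\cdot)\leq-ce^{-\mu T}\ \text{ on }\mathcal C^+,\qquad\tilde w(-S,\cdot)\leq-ce^{-\mu T}\ \text{ on }\mathcal C^-,
\end{equation}
where $c>0$ depends on $\mathcal C^\pm$ but not on $T$.

\emph{Step 2: an intermediate time.} Let $\hat\rho$ be the point at arclength $\xi_0$ on the stable horocycle through $\varphi_{-S}\rho$ with direction $n$, so that $\hat\rho\to\hat\rho^-$. Given a splitting $S=S_++S_-$, set
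$$
\rho_*=\varphi_{-S_+}\rho,\qquad D_\pm=D_{\rho_*}(\pm S_\pm).
$$
The point $\varphi_{S_-}\hat\rho$ lies on the stable horocycle through $\rho_*$ with direction $n$, at a distance $r\asymp1/D_-$ along it.

Fix a small $\eta>0$. For $T$ large, the intermediate value theorem gives a splitting for which $r=\eta/D_+$. By \ref{H4} and $\mu<\chi_1\beta_1$,
\begin{equation}\label{small}
r^2\asymp\frac\eta{D_+D_-}=o(e^{-\mu T}).
\end{equation}
In particular $r\to0$ and $S_\pm\to+\infty$ as $T\to+\infty$.

\emph{Step 3: a subharmonic function.} Let $(\rho(Z),\tau(Z))$ be the curve of Lemma \ref{lem_tube}\ref{tb} through $(\rho_*,\tau_1^0)$, for the vector $n$. We restrict $\Phi$ to this curve, with $t_1=-S_+$, $\sigma=\sigma^0$, $\tau_\ell=\tau^0_\ell$ for $\ell\geq2$, and the remaining variables as in Step 1. For $|Z|<2$, we set
$$
f(Z)=r^{-2}\big(\Phi(\rho(rZ),\tau(rZ))-\Lambda(y^0)\big)-v_1\Re(cZ^2).
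$$
This function is subharmonic, and $f(0)=0$. By \eqref{defw} and Lemma \ref{lem_tube}\ref{tb},
\begin{equation}\label{fbound}
f(Z)\leq r^{-2}\,\tilde w(-S_+,\rho(rZ))+\tfrac12v_1A_{\rho_*}(0)\,x^2+O(r),
\end{equation}
where $x\asymp\Im Z$. In particular $f\leq C(\Im Z)^2+O(r)$.

\emph{Step 4: the hole in the past.} Let $Z_0=\pm1$ be the sign of $\xi_0$. The point $\rho(rZ_0)$ is within $o(r)$ of $\varphi_{S_-}\hat\rho$. Let $c_1$ be a small constant. If $|Z-Z_0|\leq c_1$, then by \ref{H1} and \ref{H2} the point $\varphi_{-S_-}\rho(rZ)$ is within $Cc_1$ of $\hat\rho^-$, and $D_{\rho(rZ)}(-S_-)\asymp1/r$.

By \eqref{deep} and \eqref{small}, Proposition \ref{prop_decay}\ref{crude} applies with a fixed radius and $\theta\asymp r^2$. It gives $\tilde w(-S_+,\rho(rZ))\leq-c_2r^2$. Decreasing $c_1$ and using \eqref{fbound}, we get for $T$ large
\begin{equation}\label{fneg}
f\leq-c_2/2\qquad\text{on }\{|Z-Z_0|\leq c_1\}.
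\end{equation}
The constants $c_1$ and $c_2$ do not depend on $\eta$.

\emph{Step 5: the boundary point in the future.} Fix $\eps>0$, and consider the points $Z$ with $|Z|<2$ and $x\geq\eps$. By the local product structure, $\varphi_{S_+}\rho(rZ)$ is within $O(r)$ of a point of the local leaf $W^u(\rho)$. By \ref{H2}, the position of this point in normal coordinates of the horosphere is $\eta xn+O(\eta^2+r)$.

Since $n$ is an exterior normal, for $\eta$ small the discs $W^u_{(1-\eps)\eta x}(\varphi_{S_+}\rho(rZ))$ accumulate, as $T\to+\infty$, only on a compact subset of $W^u(\rho)\setminus K_b$. So there exists $\delta>0$, independent of $T$ and $Z$, such that their $\delta$-neighborhoods eventually lie in a fixed compact set $\mathcal C^+$ disjoint from $K_b$.

By \eqref{deep} and \eqref{small}, Proposition \ref{prop_decay}\ref{sharp} applies at $\rho(rZ)$, with radius $(1-\eps)\eta x$ and time $S_+$. By \ref{H1} and the continuity of $A_\rho(0)$, it gives, for $\eta$ small and $T$ large,
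$$
\tilde w(-S_+,\rho(rZ))\leq-(1-C\eps)\,\tfrac12v_1A_{\rho_*}(0)\,x^2r^2 .
$$
This cancels the quadratic term in \eqref{fbound} up to $O(\eps)$. For $0\leq x\leq\eps$ that term is itself $O(\eps)$. Hence
\begin{equation}\label{fhalf}
f\leq C\eps\qquad\text{on }\{|Z|<2,\ \Im Z\geq0\}.
\end{equation}

\emph{Step 6: contradiction.} Let $\eps\to0$, choosing each time $\eta$ small enough and then $T$ large enough. By (A1), a subsequence of the functions $f$ converges to a subharmonic function $f_\infty$ on $\{|Z|<2\}$, with $f_\infty(0)\geq0$ and $f_\infty\leq C(\Im Z)^2$. By \eqref{fneg} and \eqref{fhalf}, $f_\infty$ is nonpositive and not identically zero on the upper half-disc.

By (A3), $f_\infty(Z)\leq-c\Im Z$ for small $Z$ with $\Im Z>0$. The mean of $f_\infty$ on a small circle $|Z|=R$ is then at most $-c'R+CR^2<0$. This contradicts $f_\infty(0)\geq0$.
\end{proof}

\subsection{End of the proof}
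It suffices to find $b\in\B$ such that $K_b$ contains a whole strong stable or unstable leaf. Indeed, $K_b=SM_1$ then follows from \ref{H3}. Since $K$ is closed and invariant and $\B$ is minimal, the same holds at $b^0$, which contradicts \eqref{b0}.

\paragraph{When $M_1$ is a surface.}
Take $\rho\in K_{b^0}$. If the curve $W^u(\rho)$ is contained in $K_{b^0}$, we are done. Otherwise, some component of $W^u(\rho)\setminus K_{b^0}$ has an endpoint, and there is an exterior normal at this endpoint. Proposition \ref{prop_edge} then provides a whole stable leaf.

\paragraph{When $M_1$ has constant curvature.}
Write its orthonormal frame bundle as $\Gamma\backslash G$, where $G$ is the isometry group of the universal cover. Let $n^+(x)$ and $n^-(\xi)$, for $x,\xi\in\R^d$, be the unstable and stable horospherical subgroups. They act on $(\Gamma\backslash G)\times\B$ by right translation on the first component. We lift the flow $\psi_T$, and the part of $K$ lying over $\B$, to this compact space, keeping the same notation.

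Let $V\subset\R^d$ be a subspace of maximal dimension, possibly zero, such that
$$
K_V=\{p\mid p\,n^-(V)\subset K\}
$$
is nonempty. If $V=\R^d$ we are done, so we assume that $V\neq\R^d$.

The flow and $n^-(V)$ generate a solvable group preserving the compact set $K_V$. So $K_V$ carries an invariant probability measure that is ergodic for this group. Since the flow contracts $n^-(V)$, every flow-invariant $L^2$ function is $n^-(V)$-invariant (Mautner's phenomenon). The measure is therefore ergodic for the flow. Its support $\mathcal Z$ is $n^-(V)$-invariant, and the set of points $p\in\mathcal Z$ whose $\alpha$-limit set equals $\mathcal Z$ is dense in $\mathcal Z$.

Take such a point $p$, and let $\Sigma=\{x\in\R^d\mid p\,n^+(x)\in K\}$. Let $n$ be an exterior normal to $\Sigma$ at some point $x$. The $\alpha$-limit set of $p\,n^+(x)$ is also $\mathcal Z$. By Proposition \ref{prop_edge}, $\mathcal Z\,n^-(\R n)\subset K$, and hence $\mathcal Z\,n^-(V+\R n)\subset K$. By maximality, $n\in V$.

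Since $0\in\Sigma$, it follows from (A6) that $V^\perp\subset\Sigma$. By density,
\begin{equation}\label{perp}
\mathcal Z\,n^+(V^\perp)\subset K .
\end{equation}

Let $x_1\in V^\perp$ be a unit vector. On the boundary $\R^d\cup\{\infty\}$, the group $n^+$ acts by translations. With a suitable normalization, $n^-(\xi)$ is generated by the vector field $|y|^2\xi-2(\xi\cdot y)y$. For $\xi\in V$ we have $\xi\cdot x_1=0$, and therefore
$$
g_R:=n^+(-Rx_1)\,n^-(\xi/R^2)\,n^+(Rx_1)\longrightarrow n^+(\xi)\qquad\text{as }R\to+\infty.
$$
Let $p\in\mathcal Z$, and let $p_\infty$ be a limit point of $p\,n^+(Rx_1)$. For $\xi\in V$ and $x\in V^\perp$, \eqref{perp} gives
$$
p\,n^+(Rx_1)\,g_R\,n^+(x)=p\,n^-(\xi/R^2)\,n^+(Rx_1+x)\in K .
$$
In the limit, $p_\infty n^+(\xi+x)\in K$. So $K$ contains a whole unstable leaf. This proves Proposition \ref{prop_main}, and with it Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1} and of Corollary \ref{cor}}\label{sec_proof1}
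If Theorem \ref{thm1} fails for some $\eps>0$, there exist $\delta_j\to0$, $\lambda_j\to+\infty$ and normalized $u_j\in\mathcal E_{\delta_j}(\lambda_j)$, all violating the same item. With $h_j=1/\lambda_j$, they satisfy \ref{W}. Along a subsequence they have a profile $\Lambda$, which is $1$-Lipschitz and vanishes at $0$. By Theorem \ref{thm2}, $h_j\log|u_j|\to\phi=\Lambda\circ y$. In analytic charts, $|\phi(z)|\leq C|\Im z|$.

\subsection{Proof of \ref{i1}}
Cover $M$, with bounded overlap, by coordinate cubes of side $2r$. Along a further subsequence, the set $\{|u_j|\leq e^{-\eps/h_j}\}$ has relative measure at least $c\eps$ in one fixed cube.

For $j$ large, $h_j\log|u_j|\leq Cr$ on the concentric polydisc of radius $4r$. By (A4), $h_j\log|u_j|\leq Cr-\kappa\eps$ on the polydisc of radius $2r$, where $\kappa>0$ does not depend on $r$. For $r$ small, this contradicts $\phi\geq-Cr$.

\subsection{Proof of \ref{i2}}
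Suppose that $u_j$ vanishes to order at least $\eps/h_j$ at points $x_j\to x$. The Schwarz lemma gives $\phi(z)\leq C+\eps\log|z-x|$ near $x$. This contradicts the boundedness of $\phi$.

\subsection{Proof of Corollary \ref{cor}}
Let $I^2$ be the integral in the statement, and let $\|f\|_*=\|e^{-\eps\sqrt\triangle}f\|$. Choose $\zeta\in C_c^\infty(0,T)$ with integral $1$ and $|\hat\zeta(s)|\leq Ce^{-|s|^{2/3}}$. For an eigenvalue $\lambda^2$, with spectral projector $\Pi_\lambda$, set
$$
f_\lambda=\int\zeta(t)\,e^{it(\triangle-\lambda^2)}f\,dt.
$$
Then $\Pi_\lambda f_\lambda=\Pi_\lambda f$ and $\|f_\lambda\|_{L^2(\omega)}\leq CI$. Let $R$ be large.

Suppose that $\lambda>R$. For fixed $\delta>0$, the part of $f_\lambda$ with frequencies outside $[(1-\delta)\lambda,(1+\delta)\lambda]$ has norm at most $Ce^{-c\lambda^{4/3}}\|f\|_*$. Applying Theorem \ref{thm1} to the remaining part, with $\delta$ small, we get
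$$
\|\Pi_\lambda f\|\leq Ce^{\eps\lambda/2}\big(I+e^{-c\lambda^{4/3}}\|f\|_*\big).
$$

Suppose that $\lambda\leq R$. We use instead the inequality $\|u\|\leq Ce^{CR}\|u\|_{L^2(\omega)}$, which holds for all $u$ with frequencies in $[0,2R]$ (see \cite{BM}). It gives
$$
\|\Pi_\lambda f\|\leq Ce^{CR}\big(I+e^{-cR^{4/3}}\|f\|_*\big).
$$

Multiplying by $e^{-\eps\lambda}$ and summing, we obtain $\|f\|_*\leq C_RI+\frac12\|f\|_*$ for $R$ large enough. The corollary follows.

\appendix
\section{Appendix}
\subsection{Some facts on subharmonic functions}
\begin{enumerate}[label=(A\arabic*),leftmargin=1.2cm]
\item (Compactness and Hartogs' lemma, \cite[Theorem 4.1.9]{Ho}.) On a connected complex manifold, let $\Phi_j$ be plurisubharmonic functions that are locally uniformly bounded above and do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi$. Along it,
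$$
\limsup_j\max_{\mathcal C}(\Phi_j-\Psi)\leq\max_{\mathcal C}(\Phi-\Psi)
$$
for every compact set $\mathcal C$ and every continuous $\Psi$. By the mean value inequality, the maxima converge if the right-hand one is reached in the interior of $\mathcal C$.
\item If $f\leq0$ is subharmonic on $\{-a<\Im Z<L\}$ and $f\leq-1$ on $[-r,r]$, then $f(T)\leq-ce^{-\pi|T|/L}$ for real $T$, with $c=c(a,L,r)>0$. This follows by comparison with the Green potential of the segment.
\item (Hopf's lemma.) If $f\leq0$ is subharmonic and not identically zero on an upper half-disc centered at $0$, then $f(Z)\leq-c\Im Z$ near $0$, for some $c>0$.
\item If $f\leq0$ is plurisubharmonic on the polydisc of radius $4$ in $\C^n$, and $f\leq-1$ on a subset of $[-1,1]^n$ of measure at least $\alpha>0$, then $f\leq-\kappa(\alpha,n)<0$ on the polydisc of radius $2$. For $n=1$ this is the two-constants theorem, since a real set of length $\alpha$ has capacity at least $\alpha/4$. The general case follows by Fubini's theorem and induction.
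\end{enumerate}

\subsection{The theorems of Boutet de Monvel and Bony}\label{app_tube}
\begin{enumerate}[label=(A\arabic*),leftmargin=1.2cm,start=5]
\item (See \cite{BdM,St,Z2}.) On a closed real-analytic Riemannian manifold, all eigenfunctions extend holomorphically to a Grauert tube of some radius $\tau_*>0$. Let $(e_k)$ be an orthonormal eigenbasis, with eigenvalues $\nu_k^2$. For $0<\tau<\tau_*$ and every finite sum $f=\sum a_ke_k$,
$$
\sup_{\tau(z)\leq\tau}|e_k(z)|\leq C_\tau(1+\nu_k)^Ce^{\tau\nu_k},\qquad
|a_k|\,e^{\tau\nu_k}\leq C_\tau(1+\nu_k)^C\max_{\tau(z)=\tau}|f(z)| .
$$
Both bounds follow from the fact that $e^{-\tau\sqrt\triangle}$, followed by analytic continuation, is an isomorphism from Sobolev spaces on the manifold onto Hardy--Sobolev spaces on the boundary of the tube of radius $\tau$.
\item (See \cite{Bony}.) A nonzero vector $n$ is an \emph{exterior normal} to a closed set $\Sigma$ at $x\in\Sigma$ if there is a $C^2$ function $g$ with $g(x)=0$ and $\nabla g(x)=n$, such that $g\leq0$ on $\Sigma$ near $x$. If a Lipschitz vector field is orthogonal to all exterior normals of $\Sigma$, then its flow preserves $\Sigma$.
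\end{enumerate}

\end{document}
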